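# Truthful Combinatorial Auctions with Few Copies: Near-Optimal Welfare Below Logarithmic Supply

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a universally truthful mechanism for combinatorial auctions with XOS bidders and $B$ copies of each of $m$ items. It needs no prior, makes one query per bidder, and obtains in expectation a fraction
$$1-O\Big(\frac1{\sqrt B}+\frac{\log\log m}{B}\Big)$$
of the optimal welfare. Earlier truthful mechanisms needed $\Omega(\log m)$ copies to approach the optimum, while ours needs $O(\log\log m)$. For $(\log\log m)^2\le B\le m^{1/3}$ the loss is $O(1/\sqrt B)$, and we show that this is optimal among all algorithms with polynomial communication, truthful or not.

## 1 Introduction

In a multi-unit combinatorial auction, a seller holds $B$ copies of each item in a set $M$ of size $m$. Each of $n$ bidders has a private valuation $v_i:2^M\to\mathbb R_{\ge0}$ and can use at most one copy of each item. The seller wants bundles $A_1,\dots,A_n$, with no item in more than $B$ of them, that maximize the *welfare* $\sum_i v_i(A_i)$. We look for mechanisms that run in polynomial time with value and demand queries and are *universally truthful*: for every outcome of the coin tosses, no bidder gains by answering falsely.

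Bartal, Gonen, and Nisan [BGN03] showed that truthful approximation gets easier as the supply grows. With $B=\Omega(\varepsilon^{-2}\log m)$, Lavi and Swamy [LS05] obtain a $1-\varepsilon$ fraction of the optimum, truthfully in expectation. Kesselheim, Radke, Tönnis, and Vöcking [KRTV14] give a truthful online mechanism with ratio $1-O(\sqrt{\log m/B})$ for bidders in random order. Exponentially updated item prices also approach the optimum at logarithmic supply [AD15, GM16, GSW25]. For general valuations, online algorithms need this much supply even without incentives [AWY14].

That lower bound relies on complements, where one missing item ruins a bundle. For *XOS* valuations, which include all submodular ones, a missing item costs only its own contribution. Indeed, when the bidders' distributions are known, posted prices approach the optimum as $B$ grows, regardless of $m$ [CDHW25]. Without priors, work on XOS bidders has concentrated on $B=1$. There the approximation factor fell from $O(\log m)$ [KV12], through [Dob16, AS19, AKS21], to the $O(\log\log m)$ of Rubinstein and Singla [RS26]. These mechanisms serve only a small random part of the bidders, so they do not come close to the optimum. To our knowledge, no truthful mechanism was known to do so with $o(\log m)$ copies. How much supply does truthfulness require for XOS bidders, and how fast can the loss vanish?

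**Our Result.** We reduce the required supply exponentially and determine the optimal loss over a wide range of $B$.

> **Main Result.** For XOS bidders and $B$ copies of each item, there is a universally truthful posted-price mechanism with expected welfare
> $$\Big(1-O\Big(\frac1{\sqrt B}+\frac{\log\log m}{B}\Big)\Big)\cdot\mathsf{OPT}.$$
> It makes one value or demand query per bidder, and it also works online when bidders arrive in random order.

Thus $O(\varepsilon^{-2}+\varepsilon^{-1}\log\log m)$ copies suffice for ratio $1-\varepsilon$. Three further results complete the picture.

- For every $B$ we get an $O(1+\log\log m/B)$-approximation (Theorem 3). At $B=1$ this is the bound of [RS26].
- For $B\le m^{1/3}$, every algorithm with polynomial communication loses $\Omega(1/\sqrt B)$ (Theorem 4). Hence for $(\log\log m)^2\le B\le m^{1/3}$ the optimal loss is $\Theta(1/\sqrt B)$, with or without truthfulness.
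- The term $\log\log m/B$ is necessary for online mechanisms that, like ours, observe only purchases and grand-bundle values (Theorem 5).

**Our Techniques.** Each item is priced using only its own sales. Suppose the auction lasts $B$ units of time, so that one sale per unit is the right pace. The familiar exponential rule raises the price by a factor $1+1/K$ at each sale and lets it decay in between. With $K\approx\sqrt B$ it tracks demand accurately. However, it sells $\Theta(K)$ extra copies for each doubling of the price, and there are $\Theta(\log m)$ doublings to get through.

We place the exponential rule at the leaves of a binary tree of price scales. An internal node tests a high price for a limited time. If enough copies sell, the whole subtree is skipped. If not, the time spent waiting has saved enough inventory to explore both children. Demand can change at any moment, so the search must backtrack, and it may run many tests. We show that for any fixed value $q$, all but $O(\sqrt B+\log\log m)\cdot q$ of the harm these tests do is paid for by revenue.

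Per-item binary search over $O(\log m)$ prices is due to Assadi, Kesselheim, and Singla [AKS21], as is the use here of a run with one bidder removed. Rubinstein and Singla [RS26] learn each item's price with regret logarithmic in the number of price levels. Both works learn from bidders who are not served. In our main mechanism every test is a real sale, and the search adds to the error of the exponential rule instead of multiplying it. Binary search with backtracking appears in [FRPU94]. We also use the utility–revenue accounting of [FGL15] and continuous arrival times as in [EHKS18].

**Further Related Work.** Huang [Hua26] studies how many price levels are needed for multi-unit XOS auctions with known priors. Faw, Singla, and Wang [FSW26] obtain near-optimal allocations from few samples for general requests and logarithmic supply. For a single item in random order, Kleinberg [Kle05] showed that the best online ratio is $1-\Theta(1/\sqrt B)$. Our mechanism attains this rate for all $B\ge(\log\log m)^2$.

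## 2 Preliminaries

**Notation.** We write $x^+=\max\{x,0\}$ and read $\log\log x$ as at least $1$. Prices and times are handled as exact real numbers. We do not optimize constants.

### 2.1 XOS Valuations

A valuation is XOS if it is a maximum of nonnegative additive functions. Fix an optimal allocation $(O_1,\dots,O_n)$, of welfare $\mathsf{OPT}$. For each bidder $i$ there are numbers $q_{ie}\ge0$, $e\in O_i$, such that
$$v_i(S)\ge\sum_{e\in S}q_{ie}\quad\text{for all }S\subseteq O_i,$$
with equality for $S=O_i$. Put $I_e=\{i:e\in O_i\}$ and $Q_e=\sum_{i\in I_e}q_{ie}$. Then $|I_e|\le B$ and $\sum_eQ_e=\mathsf{OPT}$.

**Query access.** A value query returns $v_i(S)$. A demand query at prices $p$ returns a bundle maximizing $v_i(S)-\sum_{e\in S}p_e$. Ties are broken by a fixed rule that prefers smaller bundles.

### 2.2 Sequential Posted Prices

A sequential posted-price mechanism visits each bidder once and sells her the bundle she demands among the items in stock. Prices may depend on earlier bidders and on coin tosses. Such a mechanism is universally truthful, since no bidder affects her own prices.

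**Utility and revenue.** Let $\mathsf{Util}_i$ be bidder $i$'s value minus her payment, and let $\mathsf{Rev}_e$ be the total paid for copies of $e$. Then $\mathsf{Welfare}=\sum_i\mathsf{Util}_i+\sum_e\mathsf{Rev}_e$.

## 3 The Backtracking-Price Mechanism

In this section the mechanism is given a number $\psi$, which should be at most $\mathsf{OPT}$ and at least $v_i(M)$ for all but a few bidders. We obtain it in §5.

### 3.1 Pricing One Item

Assume $\psi>0$. Let $H$ be the least positive integer with $2^{2^H}>2mB(\lceil\sqrt B\rceil+H)$, so $H=O(\log\log(mB))$. Define
$$K=\lceil\sqrt B\rceil+H,\qquad L=2^H,\qquad T_a=2^a\cdot\frac{\psi}{mB},\qquad s_h=\Big\lceil\frac{3K}{2^h}\Big\rceil .$$
We will use the following consequences:
$$K\ge2,\qquad \frac{T_L}{2K}>\psi,\qquad s_{h-1}\le2s_h,\qquad \sum_{h=0}^{H-1}s_h\le7K,\qquad\sum_{h=1}^Hs_h\le4K.\tag{1}$$

The rule runs during the time interval $[0,B]$ and is stopped at time $B$.

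> **PricingRule.** Run Search$(0,H)$, then Walk$(L)$.
>
> **Search$(a,h)$**
> 1. If $h=0$, run Walk$(a)$ and return.
> 2. *Test:* post the price $T_{a+2^h}/s_h$ until either $s_h$ copies have been sold in this test (it *succeeds*) or $2s_{h-1}$ time has passed (it *expires*).
> 3. If the test expired, run Search$(a,h-1)$ and then Search$(a+2^{h-1},h-1)$.
>
> **Walk$(a)$**
> 1. Set $W=T_a/2$, and always post the price $W/K$.
> 2. Between sales, let $W$ decay at rate $dW/dt=-W/K$. At each sale, multiply $W$ by $1+1/K$.
> 3. If $a<L$, return as soon as $W\ge T_{a+1}$ (the walk *succeeds*). Walk$(L)$ never returns.

Let $p(t)$ be the price posted at time $t$. For the analysis, define the *base price* $g(t)$ to be $p(t)$ during a walk, and $T_a/(28K)$ during the test of Search$(a,h)$. Both $p(t)$ and $g(t)$ are determined by the sales strictly before $t$.

The next lemma, proved in §4.2, makes no assumption on how the sales arise.

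**Lemma 3.1.** *Consider any finite sequence of sales in $[0,B]$, with revenue $\mathsf{Rev}$, in which at most $X$ sales are at a price above $\psi$. Then:*

1. *For every $t$, at most $(1+1/K)t+3K+X$ sales occur by time $t$.*
2. $\int_0^Bg(t)\,dt\le\mathsf{Rev}+T_0$.
3. *For every $q\ge0$,* $\ \int_0^B\big(\min\{p(t),q\}-g(t)\big)^+dt\le96Kq$.

In words, inventory lasts almost to the end, revenue pays for the base price, and the surcharge above the base price is small at every scale $q$.

### 3.2 Running All Items Together

> **BacktrackingMechanism$(\psi)$**
> 1. Give each bidder $i$ an independent uniform time $t_i\in[0,B]$.
> 2. Run a separate copy of PricingRule for each item $e$, with price $p_e(t)$.
> 3. At time $t_i$, sell to bidder $i$ the bundle she demands at prices $p_e(t_i)$, among the items with fewer than $B$ sales.

An item that sells out makes no further sales, but its rule keeps running. If $\psi=0$, we set $p_e=g_e=0$ throughout.

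The search tree has $O(L)=O(\log(mB))$ nodes, so the mechanism takes polynomial time. Our main technical result is the following.

**Theorem 1.** *Let $X$ be the number of bidders with $v_i(M)>\psi$. BacktrackingMechanism$(\psi)$ is universally truthful and makes one demand query per bidder. For XOS bidders,*
$$\mathbb E[\mathsf{Welfare}]\ge\Big(1-\frac{99K+X}{B}-\frac4{\sqrt B}\Big)\mathsf{OPT}-\frac\psi B .$$

## 4 The Analysis

A bidder with $v_i(M)\le\psi$ never buys an item priced above $\psi$, so Lemma 3.1 applies to every item with this $X$. Its conclusions also hold when $\psi=0$, since then only the $X$ bidders of positive value buy anything.

Let $\Delta=3K+X+B/K$. By Lemma 3.1(1), every item is in stock at all times $t<B-\Delta$. Define
$$D_e=\mathsf{Rev}_e+\sum_{i\in I_e}\big(q_{ie}-p_e(t_i)\big)^+\cdot\mathbf 1[t_i<B-\Delta].$$

**Proposition 4.1.** *For every item $e$,*
$$\mathbb E[D_e]\ge\Big(1-\frac{\Delta+96K}{B}-\frac3{\sqrt B}\Big)Q_e-T_0 .$$

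We first derive the theorem from it.

*Proof of Theorem 1.* If $t_i<B-\Delta$, bidder $i$ can buy $\{e\in O_i:q_{ie}>p_e(t_i)\}$. Her utility is then at least $\sum_{e\in O_i}(q_{ie}-p_e(t_i))^+$. Otherwise her utility is at least $0$. Hence $\mathsf{Welfare}\ge\sum_eD_e$. Now sum Proposition 4.1 over the items, and use $mT_0=\psi/B$ and $1/K\le1/\sqrt B$. ∎

### 4.1 Proof of Proposition 4.1

Fix $e$ and drop it from the notation. For each $i\in I$, the term of $i$ in $D$ is at least
$$q_i-q_i\mathbf 1[t_i\ge B-\Delta]-\big(\min\{p(t_i),q_i\}-g(t_i)\big)^+-\min\{g(t_i),q_i\}.\tag{2}$$
The second term has expectation at most $q_i\Delta/B$. We bound the last two separately.

Let $p^{-i}$ and $g^{-i}$ be the price and base price in the run without bidder $i$. These processes are independent of $t_i$, and they agree with $p$ and $g$ at all times $t\le t_i$.

**Claim 4.2.** *For each $i\in I$,* $\ \mathbb E\big(\min\{p(t_i),q_i\}-g(t_i)\big)^+\le96Kq_i/B$.

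*Proof.* The expectation equals $\frac1B\,\mathbb E\int_0^B(\min\{p^{-i}(t),q_i\}-g^{-i}(t))^+dt$. Apply Lemma 3.1(3) to the run without $i$. ∎

The same argument does not suffice for the last term of (2), because removing a bidder can change the revenue drastically. We instead compare with the actual run, through the number of bidders who have yet to arrive.

**Claim 4.3.** $\ \mathbb E\sum_{i\in I}\min\{g(t_i),q_i\}\le\mathbb E[\mathsf{Rev}]+T_0+3Q/\sqrt B$.

*Proof.* For each $i$,
$$\mathbb E\min\{g(t_i),q_i\}=\mathbb E\int_0^B\min\{g(t),q_i\}\,\frac{\mathbf 1[t_i>t]}{B-t}\,dt,\tag{3}$$
since both sides equal $\frac1B\int_0^B\mathbb E\min\{g^{-i}(t),q_i\}\,dt$. For $c\ge0$, put
$$n_c=|\{i\in I:q_i>c\}|,\qquad Y_c(t)=\frac{|\{i\in I:q_i>c,\ t_i>t\}|}{B-t}.$$
Summed over $i\in I$, the integrand in (3) is
$$\int_0^{g(t)}Y_c(t)\,dc\ \le\ g(t)+\int_0^\infty(Y_c(t)-1)^+\,dc.\tag{4}$$

The last integral does not involve the prices. The variable $Y=Y_c(t)$ is a scaled binomial with mean $\mu=n_c/B\le1$ and variance at most $\mu/(B-t)$. There are two cases.

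- If $\mu\ge1/2$, then $\mathbb E(Y-1)^+\le\mathbb E|Y-\mu|\le\sqrt{\mu/(B-t)}\le\sqrt2\,\mu/\sqrt{B-t}$.
- If $\mu<1/2$, then $(Y-1)^+\le\frac{(Y-\mu)^2}{4(1-\mu)}\le(Y-\mu)^2$, and also $(Y-1)^+\le Y$. So $\mathbb E(Y-1)^+\le\min\{\mu/(B-t),\mu\}\le\mu/\sqrt{B-t}$.

In both cases,
$$\int_0^B\mathbb E(Y_c(t)-1)^+dt\le2\sqrt2\,\mu\sqrt B\le\frac{3n_c}{\sqrt B}.$$
Integrate (4) over $t$ and take expectations. The claim follows from $\int_0^\infty n_c\,dc=Q$ and Lemma 3.1(2). ∎

Summing (2) over $i\in I$, applying both claims, and adding $\mathbb E[\mathsf{Rev}]$ proves the proposition. ∎

### 4.2 Proof of Lemma 3.1

The calls to Search form a depth-first traversal of part of a binary tree. The call Search$(a,h)$ corresponds to the interval $(a,a+2^h]$, where $2^h$ divides $a$, and it occurs at most once. We call $h$ its *height*.

**Part 1.** A test of height $h$ makes at most $s_h$ sales.

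Consider a walk that has run for time $d$ and made $\sigma$ sales. Then $W=\frac{T_a}2(1+1/K)^\sigma e^{-d/K}$. We use $\ln(1+1/K)\ge1/(K+1)$.

If $a<L$, then always $W\le(1+1/K)T_{a+1}$, and $T_{a+1}$ is four times the initial $W$. Since $K\ge2$,
$$\sigma\le1+(K+1)\ln4+(1+1/K)d\le s_0+(1+1/K)d.$$

If $a=L$, then (1) shows that $W\le(1+1/K)T_L/2$ just after any sale at a price of at most $\psi$. There are at most $X$ other sales. So always $W\le(1+1/K)^{X+1}T_L/2$, which gives $\sigma\le X+1+(1+1/K)d$.

Give each call of height $h$ an allowance of $s_h$ sales. Every call other than the root is one of the two children of an expired test. An expired test of height $h$ lasted $2s_{h-1}$, which is exactly the sum of its children's allowances. So the allowances of all calls begun by time $t$ total at most $s_H$ plus the time spent in expired tests. Adding the remaining sales of the walks, there are at most
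$$s_H+X+1+(1+1/K)t$$
sales by time $t$. Finally, $s_H+1\le3K$.

**Part 2.** Let *epoch $a$* be the period during which the current test or walk has first argument $a$. An epoch consists of expired tests of decreasing heights, followed by one test or walk that either succeeds or is still running at time $B$. After a success on an interval with right endpoint $b$, the next epoch is epoch $b$.

By (1), the tests of an epoch last at most $\sum_{h=1}^H2s_{h-1}\le14K$ in total. They therefore contribute at most $T_a/2$ to $\int g$.

During a walk, $W$ decreases at a rate equal to the price, and each sale increases it by the price paid. So the walk contributes to $\int g$ exactly $T_a/2$, plus its revenue, minus its final value of $W$.

A successful test with right endpoint $b$ earns revenue $T_b$, and a successful walk with right endpoint $b$ ends with $W\ge T_b$. Hence, if epoch $a$ is followed by epoch $b$,
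$$\int_{\text{epoch }a}g\ \le\ (\text{revenue of epoch }a)+T_a-T_b .$$
The last epoch satisfies the same bound without the term $-T_b$. The sum over epochs telescopes to at most $\mathsf{Rev}+T_0$.

**Part 3.** Assume $q>0$. The integrand is zero during walks. It is also zero during the test of Search$(a,h)$ unless $T_a<28Kq$. That test lasts at most $2s_{h-1}\le4s_h$, so it contributes at most
$$4\min\{T_{a+2^h},\,s_hq\}.$$
Fix $h\ge1$ and split the contributing tests of height $h$ into two groups.

- *Tests with $T_{a+2^h}\le s_hq$.* The numbers $T_{a+2^h}$ are distinct terms of a geometric sequence with ratio $2$, so they sum to at most $2s_hq$.
- *All other tests.* These satisfy $2^{-2^h}s_hq<T_a<28Kq$. Since $28K/s_h<2^{h+4}$, the index $a$ lies in an open interval of length at most $2^h+h+4\le4\cdot2^h$. As $2^h$ divides $a$, there are at most four such tests.

Height $h$ thus contributes at most $4(2+4)s_hq=24s_hq$. By (1), the total is at most $96Kq$. ∎

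## 5 Removing the Need for an Estimate

We take $\psi$ from a random sample of bidders, as in [DNS06]. The sample must be small here, because its welfare is lost. It is therefore important that Theorem 1 tolerates some bidders above $\psi$.

**Theorem 2.** *For XOS bidders and $B$ copies of each item, there is a polynomial-time universally truthful mechanism, making one value or demand query per bidder, with*
$$\mathbb E[\mathsf{Welfare}]\ge\Big(1-\frac{99K}{B}-\frac7{\sqrt B}\Big)\mathsf{OPT}=\Big(1-O\Big(\frac1{\sqrt B}+\frac{\log\log m}B\Big)\Big)\mathsf{OPT}.$$
*It can be run online if the bidders arrive in uniformly random order and $n$ is known.*

*Proof.* Sample each bidder independently with probability $\delta=1/\sqrt B$. Sampled bidders report $v_i(M)$, receive nothing, and pay nothing. Let $\psi$ be the largest report, or $0$ if there is none. Run BacktrackingMechanism$(\psi)$ on the other bidders. Truthfulness is immediate.

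Let $\mathsf{OPT}'$ be the optimum for the unsampled bidders. Then $\mathsf{OPT}'\le\mathsf{OPT}$, $\mathbb E[\mathsf{OPT}']\ge(1-\delta)\mathsf{OPT}$, and $\psi\le\mathsf{OPT}$. Given the sample, Theorem 1 yields expected welfare at least
$$\mathsf{OPT}'-\Big(\frac{99K+X}B+\frac4{\sqrt B}+\frac1B\Big)\mathsf{OPT}.$$

List the bidders in decreasing order of $v_i(M)$. Every bidder counted by $X$ precedes all sampled bidders, so $\mathbb E[X]\le\sum_{j\ge1}(1-\delta)^j\le\sqrt B$. Taking expectations gives the stated inequality. The asymptotic form follows from $K=O(\sqrt B+\log\log m)$.

To run online, draw $n$ independent uniform numbers in $[0,1]$ and assign them to the arrivals in increasing order. Bidders with numbers below $\delta$ form the sample. Rescale the other numbers to $[0,B]$. ∎

Theorem 2 is vacuous for very small $B$. In that range we simulate a larger supply.

**Theorem 3.** *For every $B\ge1$, there is a polynomial-time universally truthful $O(1+\log\log m/B)$-approximation for XOS bidders.*

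*Proof.* Choose $B_0=O(\log\log m)$ so that Theorem 2 gives ratio at least $1/2$ for every supply of at least $B_0$. We may assume $B<B_0$. Let $G=2\lceil B_0/B\rceil$ and $B'=GB/2\ge B_0$.

Simulate the mechanism of Theorem 2 with supply $B'$, with one change. There are $G$ stores, each holding $B$ copies of every item. Each unsampled bidder visits an independent uniformly random store, and may buy only items that are also in stock there. All stores share the same prices, which are driven by total sales.

Lemma 3.1 holds for arbitrary sales. The proof of Proposition 4.1 is also unchanged, with each bidder's store treated as her own independent randomness. The calculation in Theorem 2 therefore gives $\mathbb E\sum_eD_e\ge\mathsf{OPT}/2$, since the optimum only grows with the supply.

At any time, at most $B'/B=G/2$ stores have run out of a given item. So, conditioned on the past, an item with fewer than $B'$ total sales is offered to the current bidder with probability at least $1/2$. The simulated welfare is then at least $\frac12\mathbb E\sum_eD_e\ge\mathsf{OPT}/4$ in expectation.

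Choose one store uniformly at random in advance, and carry out only its sales. Bidders at the other stores receive nothing and pay nothing. This is feasible and universally truthful, and its expected welfare is at least $\mathsf{OPT}/(4G)$. ∎

## 6 Lower Bounds

The first bound adapts the set-disjointness reductions of [Nis02, DNS05]. It applies to every algorithm with polynomial communication, including those that use value and demand queries.

**Theorem 4.** *Let $m$ be sufficiently large and $B\le m^{1/3}$. A randomized blackboard protocol with expected welfare at least $(1-\frac1{24\sqrt B})\mathsf{OPT}$ on all instances with $2B$ XOS bidders must communicate $\exp(\Omega(m/B^2))$ bits.*

*Proof.* We use the following result of [CKS03]. Suppose $n$ players hold sets $X_i\subseteq[\ell]$ that are either pairwise disjoint, or have one common element and are otherwise disjoint. Deciding which case holds, with error at most $1/3$, requires $\Omega(\ell/(n\log n))$ bits.

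Let $n=2B$ and $\ell=\lfloor\exp(m/(128B^2))\rfloor$. Independently for each $j\in[\ell]$ and each item $e$, choose a uniformly random set of $B$ bidders. Let $S_{ij}$ be the set of items for which bidder $i$ is chosen under index $j$.

Fix distinct indices $j_1,\dots,j_n$. The numbers $Z_e=|\{i:e\in S_{ij_i}\}|$ are independent $\mathrm{Bin}(2B,1/2)$ variables, and
$$\mathbb E(B-Z_e)^+=\frac B2\binom{2B}B4^{-B}\ge\frac{\sqrt B}4 .$$
By Hoeffding's inequality,
$$\sum_e\min\{B,Z_e\}\le mB\Big(1-\frac1{8\sqrt B}\Big)\tag{5}$$
fails with probability at most $e^{-m/(32B)}$. There are at most $\ell^n\le e^{m/(64B)}$ tuples of indices, so we can fix sets $S_{ij}$ for which (5) holds for all of them.

Define $v_i(S)=\max_{j\in X_i}|S\cap S_{ij}|$, or $0$ if $X_i$ is empty. If the sets $X_i$ share an element, then $\mathsf{OPT}=mB$. By Markov's inequality, the protocol's welfare then exceeds the right side of (5) with probability at least $2/3$. If the sets are pairwise disjoint, (5) bounds the welfare of every allocation. After the protocol, the bidders can announce their values with $O(n\log m)$ more bits, which decides the disjointness problem. ∎

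Call an online mechanism *purchase-based* if it posts item prices, possibly infinite, and learns only each bidder's value $v_i(M)$ and the bundle she buys. The mechanism of Theorem 2 is purchase-based.

**Theorem 5.** *In random order, every purchase-based mechanism has ratio at most $1-\Omega(\min\{1,\log\log m/B\})$, even for unit-demand bidders.*

*Proof.* Assume $m$ is large. Let $R=\lfloor\log_4(m-1)\rfloor-1$ and $\Lambda=4^{R+1}$. One item is special. For each other item $e$, independently draw $V_e\in\{4,4^2,\dots,4^R\}$ with probability proportional to $1/V_e$.

Create $2B$ unit-demand bidders for $e$. Of these, $B$ *high* bidders value $e$ at $2V_e$, and $B$ *low* bidders value it at $V_e$. Every bidder values the special item at $\Lambda$, so $v_i(M)=\Lambda$ reveals nothing. We have $\mathsf{OPT}=B\Lambda+2B\sum_eV_e$. Since $\sum_eV_e\ge\Lambda$, it follows that $\mathbb E[\mathsf{OPT}]\le3B\sum_e\mathbb E[V_e]$.

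Suppose $x_e$ high bidders of $e$ do not buy $e$, and $y_e$ low bidders do. Call these events *mistakes*. Feasibility gives $y_e\le x_e$, so
$$\mathsf{OPT}-\mathsf{Welfare}\ge\sum_eV_e(2x_e-y_e)\ge\tfrac12\sum_eV_e(x_e+y_e).$$

Fix $e$. Condition on the mechanism's coins, on the positions at which the bidders of $e$ arrive, and on the valuations at all other positions. A bidder of $e$ buys $e$ according to whether her value clears a threshold determined by the prices and the stock. This one bit is all she reveals.

Let $J=\min\{\lceil B/2\rceil,\lfloor\log_2R\rfloor-1\}$. The thresholds faced by the first $J$ bidders of $e$ come from a binary decision tree with fewer than $2^J\le R/2$ nodes. The intervals $[4^j,2\cdot4^j]$ are disjoint. So for at least $R/2$ values of $V_e$, no threshold of the tree lies in $[V_e,2V_e]$.

For such a value, at each of these $J$ arrivals a high and a low bidder would act alike. Given the past, each type has probability at least $1/4$, so the expected number of mistakes is at least $J/4$. All $R$ values contribute equally to $\mathbb E[V_e]$. Therefore
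$$\mathbb E[\mathsf{OPT}-\mathsf{Welfare}]\ge\frac J{16}\sum_e\mathbb E[V_e]\ge\frac J{48B}\,\mathbb E[\mathsf{OPT}].$$
Some instance in the support thus has relative loss at least $J/(48B)$. ∎

Together with Kleinberg's $\Omega(1/\sqrt B)$ bound for online selection [Kle05], Theorem 5 shows that both terms of Theorem 2 are necessary for purchase-based mechanisms when $B\ge\log\log m$.

## 7 Concluding Remarks and Open Problems

For XOS bidders, doubly logarithmic supply suffices for a truthful mechanism to approach the optimal welfare. For $(\log\log m)^2\le B\le m^{1/3}$, its loss matches that of the best efficient algorithm up to a constant factor.

Below $(\log\log m)^2$ copies, our lower bound on the second term covers only purchase-based mechanisms. We do not know whether richer queries can reduce it. We also do not know whether the method extends to subadditive bidders. Lemma 3.1 does not depend on the valuations, but our welfare bound uses additive supporting values, which subadditive valuations need not have.
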